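\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mst}{\mathsf{m}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bU}{\overline{\mathsf{U}}}
\newcommand{\bF}{\overline{\mathsf{F}}}

\begin{document}

\title[The Euler limit for hard spheres at fixed density]
{The compressible Euler limit for hard spheres at fixed density: vanishing noise case}
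\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the full nonlinear compressible Euler system, with the hard-sphere equation of state, from a gas of hard spheres at small but fixed density in any dimension $d\ge2$. The limit holds as long as the Euler solution is smooth and stays in this density range. Newton's dynamics is randomly perturbed, but the total size of the perturbation over the whole hydrodynamic time tends to zero: the sum of all kicks received by a sphere vanishes, and so does the fraction of spheres that are removed. In the Olla--Varadhan--Yau theory the accumulated noise diverges and is responsible for local equilibrium. Here local equilibrium is produced by the collisions. The proof combines the relative entropy method with a convexity property of the velocity Fisher information along the infinite hard-sphere flow.
\end{abstract}

\maketitle

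\section{Introduction}

\subsection{The model}

Let $d\ge2$ and $\T^d_L=(\R/L\mathbb Z)^d$. A configuration $\omega$ is a set of particles $\zeta_i=(x_i,v_i)\in\T^d_L\times\R^d$ with $|x_i-x_j|>1$ for $i\neq j$. The particles move freely until $e=x_i-x_j$ has length one for some pair. They then collide elastically:
\begin{equation}\label{collision}
v_i^+=v_i+\kappa e,\qquad v_j^+=v_j-\kappa e,\qquad \kappa=-(v_i-v_j)\cdot e>0 .
\end{equation}
Let $d\omega$ be the restriction of $\sum_{N\ge0}\frac1{N!}d\zeta_1\cdots d\zeta_N$ to configurations. By Alexander's theorem \cite{Al}, valid on the torus and for finitely many spheres in $\R^d$, almost every trajectory is \emph{regular}: it is global, and its collisions are binary, non-grazing, and occur at distinct times without accumulation. The resulting flow $\Phi_t$ preserves $d\omega$.

Suppose that the number of particles is proportional to $L^d$. On space and time scales of order $L$, the density $\rho$, the velocity $u$ and the temperature $\theta$ are expected to solve the compressible Euler system on $\T^d=\T^d_1$:
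\begin{equation}\label{Euler}
\left\{
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0,\\
&\partial_tE+\dv\big((E+p)u\big)=0,\qquad E=\tfrac12\rho(|u|^2+d\theta).
\end{aligned}
\right.
\end{equation}
Here $p=p(\rho,\theta)$ is the thermodynamic pressure of hard spheres, see \eqref{pressure}. It differs from the ideal gas pressure $\rho\theta$.

We perturb the flow as follows. For a nonempty finite set $A$ of particles, let $\mst(A)$ be the length of a minimal spanning tree of their positions, and put
\[
w(A)=\sum_{i\in A}\Big(a+\frac{|v_i|^2}{16}\Big),
\]
where the constant $a=a(d)$ is fixed in \eqref{choice-a}. We call $A$ a \emph{cluster} if $\mst(A)\le w(A)$. Given $\gamma>0$, we pass from a configuration $\omega_n$ to $\omega_{n+1}$ in three steps, with independent randomness.
\begin{itemize}
\item[(a)] \emph{Flow.} Apply $\Phi_{\tau}$, where $\tau$ is uniform on $[0,1]$.
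\item[(b)] \emph{Kicks.} Add to each velocity an independent centered Gaussian vector of covariance $\gamma I$.
\item[(c)] \emph{Evaporation.} Give each cluster $A$ an independent exponential clock of rate $\gamma e^{w(A)}$. Go through the clocks that ring before time $1$, in order, and delete the corresponding cluster if it is still intact.
\end{itemize}
Steps (b) and (c) take no physical time. Hence the step number $n(t)=\lfloor 2Lt\rfloor$ is reached at physical time $Lt+o(L)$. By then, the kicks received by one particle add up to a variance of at most $2t\gamma L$ per component. We are interested in the regime
\begin{equation}\label{regime}
\gamma L\longrightarrow0 .
\end{equation}
Kicks of this size could not thermalize a collisionless gas. We shall also prove that only $o(L^d)$ particles evaporate.

\subsection{Previous results and our contributions}

The derivation of \eqref{Euler} from Newton's laws at fixed density is a form of Hilbert's sixth problem which goes back to Morrey \cite{Mo}. We refer to \cite{Sp,PS} for general accounts. The rigorous results fall into three groups.\\[-8pt]

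\textit{Previous results for ``dilute gases''}:
Lanford \cite{La} derived the Boltzmann equation from hard spheres for short times, and Caflisch \cite{Ca} derived the Euler system from the Boltzmann equation. Deng--Hani--Ma \cite{DHM} reached long kinetic times and joined the two steps, without any noise. On this route the volume fraction tends to zero, and the limit has the ideal gas pressure.\\[-8pt]

\textit{Previous results for ``fixed density''}:
Hard rods were treated by Boldrighini--Dobrushin--Sukhov \cite{BDS}. They have infinitely many conservation laws, and their limit is not \eqref{Euler}. The closest work to ours is that of Olla--Varadhan--Yau \cite{OVY}, based on Yau's relative entropy method \cite{Ya}. It derives the Euler system for smooth pair potentials under two modifications. First, the kinetic energy is changed so that velocities are bounded. Second, a noise conserving momentum and energy is added. This noise is small per unit of microscopic time, but its strength accumulated over the hydrodynamic time tends to \emph{infinity}. Every local limit state is therefore invariant under the noise alone, and the proof of local equilibrium starts from this fact. The same mechanism is used by Liverani--Olla \cite{LO} and Braxmeier-Even--Olla \cite{BO}. The quantum result of Nachtergaele--Yau \cite{NY} has no noise, but assumes both an ergodic hypothesis and a bound on large velocities.\\[-8pt]

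\textit{Previous results for ``stationary states''}:
Gurevich--Suhov, in a series beginning with \cite{GS}, identified the stationary states of deterministic particle systems within a class of Gibbs states with regular many-body potentials. Genovese--Simonella \cite{GeS} studied the stationary hierarchy when the velocities are already known to be Maxwellian. Neither hypothesis is known to hold for the states that arise in a hydrodynamic limit.\\[-8pt]

\textit{Mathematical challenges and our contributions}:
We prove the nonlinear Euler limit for hard spheres at fixed density, with the classical kinetic energy, when the accumulated noise tends to \emph{zero} slowly enough. Once $\gamma L$ stays bounded, the entropy production no longer forces any symmetry on the local limit states. It only shows that they have finite Fisher information in the velocities, per unit volume. There is also a second difficulty. The energy current is cubic in the velocities, and the collisional currents are unbounded near jammed configurations, so neither is controlled by the entropy. We deal with these points as follows.
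\begin{itemize}
\item We show that the logarithmic velocity gradient of a stationary state is a Jacobi field of the infinite hard-sphere flow. Its squared length is convex in time, while its mean is constant by stationarity. The case of equality forces the positions to be Gibbsian and the velocities to be Maxwellian. The convexity itself is classical for finitely many balls; see Sinai \cite{Si70} and Wojtkowski \cite{Wo}. Chernov--Sim\'anyi \cite{CS} applied it to the normal vectors of invariant hypersurfaces, which is the finite-dimensional argument nearest to ours. We make it local by means of cluster dynamics in the sense of Sinai \cite{Si74}.
\item Since no particle can be deleted twice, step (c) gives an exponential moment for the weights of clusters. This controls the currents. It also confines all ergodic components of the limit state to a bounded low-density range which does not depend on $\gamma L$, so that the Gronwall constant is uniform.
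\end{itemize}
To our knowledge, this is the first derivation of \eqref{Euler} for hard spheres at fixed density. The purely deterministic case $\gamma=0$ is not covered, and we obtain no rate in \eqref{regime}.

\subsection{Notation}
\begin{itemize}
\item $B_r$ is the ball of radius $r$ about the origin, $\Box=[-\frac12,\frac12)^d$, and $\omega-y$ is the translate of $\omega$. A function is \emph{local} if it depends only on the particles $\omega\cap B_r$ in some fixed ball.
\item A point $y$ is \emph{free} for $\omega$ if $|y-x_i|>1$ for all $i$. The indicator of this event is $\one_y(\omega)$.
\item For a function of a $k$-tuple $\bz$ of particles and of a configuration, we write
\[
\Sigma g(\omega)=\sum_{\bz\subset\omega}g(\bz,\omega\setminus\bz),
\]
where the sum is over ordered $k$-tuples of distinct particles.
\item $S(f)=\int f\log f\,d\omega$, $\ H(f|\psi)=\int f\log(f/\psi)\,d\omega$, and $I(f)=\int\sum_i|\nabla_{v_i}f|^2f^{-1}d\omega$.
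\item $\phi(v)=(1,v,|v|^2/2)$, and $M_{u,\theta}$ is the Gaussian density with mean $u$ and covariance $\theta I$. The relation $e^{\lambda\cdot\phi(v)}=zM_{u,\theta}(v)$ identifies $(z,u,\theta)$ with a vector $\lambda=(\lambda_0,\dots,\lambda_{d+1})$ having $\lambda_{d+1}<0$. The number $z$ is the \emph{activity}.
\item The \emph{local Gibbs state} of a profile $\lambda(\cdot)$ on $\T^d$ is
\[
\psi_\lambda=\frac{e^{G_\lambda}}{Z_\lambda},\qquad G_\lambda(\omega)=\sum_i\lambda(x_i/L)\cdot\phi(v_i),\qquad Z_\lambda=\int e^{G_\lambda}d\omega .
\]
\item Constants $c,C>0$ do not depend on $L$ or $\gamma$. By the hard core, every ball contains a bounded number of particles, and the torus contains at most $CL^d$.
\end{itemize}

\subsection{Main result}

Let $\sigma$ be a finite measure on velocities. A law on configurations in $\R^d$ is a \emph{Gibbs state with activity measure $\sigma$} if, for all $g\ge0$,
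\begin{equation}\label{GNZ}
\E\,\Sigma g=\E\iint g(x,v,\omega)\,\one_x(\omega)\,dx\,\sigma(dv).
\end{equation}
This is equivalent to the usual definition \cite{NZ}. We first collect the equilibrium facts that we use.

\begin{proposition}\label{equilibrium}
There is $z_*=z_*(d)>0$ with the following properties.
\begin{itemize}
\item[(i)] If $z=\sigma(\R^d)\in(0,z_*)$, there is a unique Gibbs state $\mu_\sigma$. It is ergodic under translations, and its velocities are independent with law $\sigma/z$. The law of its positions is isotropic and depends only on $z$.
\item[(ii)] For constant $\lambda$, the logarithm of the partition function per unit volume, on a large cube or torus, converges to a limit $\Psi(\lambda)=P(z)$. The function $P$ is analytic on $(0,z_*)$, the density of $\mu_\sigma$ is $\rho(z)=zP'(z)$, and $\rho'(z)>0$.
\item[(iii)] Let $q(z)$ be the probability that two given points at distance one are both free. Then
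\begin{equation}\label{virial}
P(z)=\rho(z)+\frac{|\mathbb S^{d-1}|}{2d}\,z^2q(z).
\end{equation}
\item[(iv)] $L^{-d}\log Z_\lambda\to\int_{\T^d}\Psi(\lambda(y))\,dy$, uniformly on compact sets of continuous profiles with $z<z_*$.
\end{itemize}
\end{proposition}

\begin{proof}
Parts (i) and (ii) are the classical low-activity theory \cite[Chapters 3 and 4]{Ru}. Part (iii) is the virial formula. Indeed, spheres of diameter $s$ have pressure $s^{-d}P(zs^d)$ by scaling. On the torus, $\partial_sL^{-d}\log Z$ is minus one half of the integral of the pair correlation function over the contact sphere. The correlation functions converge uniformly at low activity, and at contact the limit for $s=1$ is $z^2q$. Hence $d(\rho-P)=-\frac12|\mathbb S^{d-1}|z^2q$. For (iv), cut the torus into large cubes. Dropping the interaction between cubes gives the upper bound, and emptying corridors of width one between them gives the lower bound.
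\end{proof}

The pressure in \eqref{Euler} is
\begin{equation}\label{pressure}
p(\rho,\theta)=\theta P(z(\rho)).
\end{equation}
A solution of \eqref{Euler} at low density determines a profile $\lambda(t,y)$. We let $f_n$ be the density of the law of $\omega_n$, and put $\psi_n=\psi_{\lambda(n/(2L),\cdot)}$.

\begin{theorem}\label{main}
Let $d\ge2$. There are $a,\rho_0>0$, depending only on $d$, such that the following holds. Let $(\rho,u,\theta)\in C^2([0,T]\times\T^d)$ solve \eqref{Euler} and \eqref{pressure}, with
\begin{equation}\label{range}
0<\rho\le\rho_0,\qquad |u|\le1,\qquad 0<\theta\le1,
\end{equation}
and let $f_0=\psi_0$. If $L\to\infty$ and $\gamma L\to\alpha\in(0,1]$, then
\begin{equation}\label{main-alpha}
\limsup_{L\to\infty}\ \max_{n\le 2LT}L^{-d}H(f_n|\psi_n)\le C\alpha,
\end{equation}
where $C$ depends only on $d$, $T$ and the solution. Moreover, there are numbers $\alpha_L\to0$, depending on the same data, such that $\alpha_L\le\gamma L\to0$ implies
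\begin{equation}\label{main-zero}
\lim_{L\to\infty}\ \max_{n\le 2LT}L^{-d}H(f_n|\psi_n)=0 .
\end{equation}
\end{theorem}

The law of large numbers for the conserved fields follows.

\begin{corollary}\label{cor}
Under the conditions of \eqref{main-zero}, for every continuous $\varphi:\T^d\to\R^{d+2}$,
\[
\sup_{t\le T}\ \E\,\Big|L^{-d}\sum_{i\in\omega_{n(t)}}\varphi(x_i/L)\cdot\phi(v_i)-\int_{\T^d}\varphi\cdot(\rho,\rho u,E)(t,y)\,dy\Big|\longrightarrow0 .
\]
The expected number of particles deleted up to step $n(T)$ is $o(L^d)$.
\end{corollary}

\begin{remark}
If $(\rho,u,\theta)(t)$ is a solution, so is $(\rho,cu,c^2\theta)(ct)$. Thus the last two conditions in \eqref{range} only fix the unit of time, and the solution need not be close to a constant. Step (c) is needed only for the moment bound \eqref{moment}. With the kicks alone, the theorem holds under the assumption that the left side of \eqref{moment} stays bounded whenever $\gamma L\to\alpha>0$.
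\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:formal} identifies the remainder left by the local Gibbs ansatz. Section \ref{sec:entropy} bounds this remainder by the relative entropy and contains the proof of local equilibrium. Section \ref{sec:proof} concludes the proofs of the theorem and the corollary.

\section{Formal analysis via local Gibbs states}\label{sec:formal}

Write \eqref{Euler} as $\partial_tU+\sum_k\partial_kF_k(U)=0$, where
\[
U=(\rho,\rho u,E),\qquad F_k(U)=u_kU+p\,(0,e_k,u_k),
\]
and set $F(0)=0$. Since $z=\int e^{\lambda\cdot\phi}dv$ and $u_k=-\lambda_k/\lambda_{d+1}$, differentiation gives
\begin{equation}\label{potentials}
U=\nabla_\lambda\Psi,\qquad F_k(U)=\nabla_\lambda(u_k\Psi).
\end{equation}
The map $\lambda\mapsto U$ is a diffeomorphism for $z<z_*$, and $F_k'(U)\nabla^2\Psi$ is symmetric by \eqref{potentials}. Therefore the solution in Theorem \ref{main} satisfies
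\begin{equation}\label{symmetric}
\partial_t\lambda+\sum_kF_k'(U)^{\mathsf T}\partial_k\lambda=0,\qquad
\int_{\T^d}\sum_k\partial_k\lambda\cdot F_k(U)\,dy=\int_{\T^d}\dv(u\Psi)\,dy=0 .
\end{equation}

Suppose that near the macroscopic point $(t,y)$ the particles carry conserved densities $V$ and currents $K=(K_1,\dots,K_d)$. Formally, the rate of growth of the relative entropy is then the spatial integral of
\begin{equation}\label{remainder}
\mathcal R(t,y;V,K)=-\partial_t\lambda\cdot(V-U)-\sum_k\partial_k\lambda\cdot\big(K_k-F_k(U)\big).
\end{equation}
If local equilibrium holds, that is, if $K=F(V)$, then \eqref{symmetric} cancels the linear terms:
\begin{equation}\label{quadratic}
\big|\mathcal R(t,y;V,F(V))\big|=\Big|\sum_k\partial_k\lambda\cdot\big[F_k(V)-F_k(U)-F_k'(U)(V-U)\big]\Big|\le C|V-U|^2 .
\end{equation}
This inequality is valid on any set of states where $V$ and $F(V)$ are bounded, by Taylor's formula near $U$ and trivially elsewhere. We thus have to prove the closure $K=F(V)$, together with such a bound.

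\section{Entropy estimate}\label{sec:entropy}

There is $C_*=C_*(d)$ such that any $N$ points in a cube of side $r$ have a spanning tree of length at most $C_*rN^{1-1/d}$ \cite{Fe}. We fix $a$ so large that
\begin{equation}\label{choice-a}
a\ge1100,\qquad \rho_1:=(C_*/a)^d<z_*/2,\qquad \rho_1|B_6|\le1/2 .
\end{equation}
We take $\rho_0=\rho(z_0)$, where $z_0<z_*/2$ is chosen in Lemma \ref{step}. Throughout this section, $\gamma L\to\alpha\in(0,1]$.

\subsection{Cluster decomposition of the dynamics}

For a configuration on the torus or in $\R^d$, put
\[
W_i=\sup\{w(A):A\text{ is a cluster containing }i\},\qquad
\mathcal B_r=\{W_i\ge\tfrac18\max(r,|x_i|)\text{ for some }i\}.
\]
Deleting particles can only decrease the $W_i$. For any translation invariant law, Markov's inequality gives
\begin{equation}\label{bad}
\mathbb P(\mathcal B_r)\le Ce^{-r/16}\,\E\sum_{x_i\in\Box}e^{W_i}.
\end{equation}
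We call $\omega$ \emph{good} if $\omega\notin\mathcal B_r$ for large $r$ and all its finite subsets have regular trajectories. Subsets of good configurations are good. The \emph{components} of a hard-sphere motion on a time interval are the classes of particles connected by collisions during that interval.

\begin{lemma}\label{blocks}
Let $\omega$ be good.
\begin{itemize}
\item[(i)] On each interval containing $0$ and contained in $[-2,2]$, there is exactly one hard-sphere motion $\Phi_t\omega$ starting from $\omega$ whose components are finite. The component $A$ of a particle $i$ has $w(A)\le W_i$, and its paths stay within distance $W_i$ of $x_i$.
\item[(ii)] Let $\omega\notin\mathcal B_r$ and $r\ge8r_0$. Then the particles visiting $B_{r_0}$, their components, and the motion of these components are the same for $\omega$ and for $\omega\cap B_r$.
\end{itemize}
\end{lemma}

\begin{proof}
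Call $A$ \emph{tight} if $\mst(A)\le w(A)/2$. Let $A$ be a finite component. Its paths, together with $|A|-1$ unit segments at contacts, form a connected network. By $|v|\le64+|v|^2/256$ and conservation of energy, the length of this network is at most
\[
\sum_{i\in A}\big(257+|v_i|^2/64\big)\le w(A)/4 .
\]
Traversing the network twice visits all initial positions, so $A$ is tight. This also proves the bounds in (i).

Define \emph{blocks} as the classes of the equivalence relation generated by belonging to a common tight set. If $i$ and $j$ are in one block, join them by a shortest chain of overlapping tight sets. Each particle lies in at most two sets of this chain, so the union of the chain is a cluster. Hence $|x_i-x_j|\le W_i$, and blocks are finite.

Now evolve each block in isolation. If components in two different blocks came into contact, the network bound would make their union tight, which is impossible. This proves existence. Conversely, finite components are tight and so lie inside blocks. This proves uniqueness.

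For (ii), a particle visiting $B_{r_0}$ under either motion satisfies $|x_i|\le r_0+W_i$. This forces $|x_i|\le r/4$ and $W_i<r/8$. Its block in $\omega$ lies in $B_r$, and is therefore also its block in $\omega\cap B_r$.
\end{proof}

By uniqueness,
\begin{equation}\label{group}
\Phi_t\Phi_s\omega=\Phi_{t+s}\omega\quad\text{if $\omega$ and $\Phi_s\omega$ are good and }|s|,|t|,|s+t|\le2 .
\end{equation}

Let $A_i$ be the component of $i$ on $[0,1]$. We define the microscopic densities and currents by
\begin{equation}\label{currents}
\begin{aligned}
\sU&=\sum_{x_i\in\Box}\phi(v_i),\qquad \sF=\sum_{x_i\in\Box}2\int_0^1j_i^\tau\,d\tau,\\
j_i^\tau&=\frac1{|A_i|}\sum_{l\in A_i}\big[\phi(v_l(\tau))\otimes(x_l(\tau)-x_i)-\phi(v_l)\otimes(x_l-x_i)\big].
\end{aligned}
\end{equation}
On the torus we use shortest representatives for differences. By Lemma \ref{blocks},
\begin{equation}\label{current-bound}
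|\sU|+|\sF|\le C\sum_{x_i\in\Box}W_i^2 .
\end{equation}

\subsection{Total entropy estimate}

Write $H_n=H(f_n|\psi_n)$. The rest of this section proves the following estimate.

\begin{proposition}\label{total}
Every sequence $L\to\infty$ has a subsequence for which there is a bounded nondecreasing function $\mathcal Y\ge0$ on $[0,T]$ with
\begin{align}
L^{-d}H_{n(t)}&\le C\big(\alpha+\mathcal Y(t)\big)+o(1)\quad\text{uniformly in }t\le T,\label{upper}\\
\mathcal Y(t)&\le C\liminf_{L\to\infty}\int_0^tL^{-d}H_{n(s)}\,ds .\label{lower}
\end{align}
The constant $C$ does not depend on $\alpha$ or on the subsequence.
\end{proposition}

We describe the gas as seen from a typical macroscopic point by the measure $\Q_L$ given by
\[
\int g\,d\Q_L=\int_0^T\!\!\int_{\T^d}\E\,g\big(s,y,\omega_{n(s)}-Ly\big)\,dy\,ds .
\]
Let $\nu_L$ be its last marginal divided by $T$. This is a translation invariant probability measure.

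\subsection{\textit{A priori} estimates for the particle system}

Let $f_n'$ and $f_n''$ be the densities obtained from $f_n$ after steps (a) and (b). Let $G_n$ and $Z_n$ be the exponent and the partition function of $\psi_n$.

\begin{lemma}\label{step}
If $z_0=z_0(d)$ is small enough, then for any continuous profile satisfying \eqref{range}, whether or not it solves \eqref{Euler},
\begin{equation}\label{one-step}
H_{n+1}+\frac\gamma2I(f_n'')\le H_n-\E\big[G_{n+1}(\Phi_\tau\omega_n)-G_n(\omega_n)\big]+\log\frac{Z_{n+1}}{Z_n}+C\gamma L^d .
\end{equation}
\end{lemma}

\begin{proof}
Liouville's theorem and convexity give $S(f_n')\le S(f_n)$. Under Gaussian convolution with variance $s$, de Bruijn's identity reads $\frac{d}{ds}S=-\frac12I$, and $I$ is nonincreasing in $s$ \cite{St}. Hence $S(f_n'')\le S(f_n')-\frac\gamma2I(f_n'')$. A kick changes the mean of $\phi(v)$ by $(0,0,d\gamma/2)$, so step (b) changes $\E G_{n+1}$ by $O(\gamma L^d)$.

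It remains to treat step (c). We have
\[
\one[A\text{ is a cluster}]\le e^{w(A)}\sum_{\text{trees on }A}\ \prod_{\text{edges }ij}e^{-|x_i-x_j|}.
\]
There are $k^{k-2}$ trees on $k$ points, and $\int e^{|v|^2/8}M_{u,\theta}\,dv$ is bounded in terms of $d$ under \eqref{range}. Thus
\begin{equation}\label{tree}
\Gamma:=\int_{\text{clusters}}|A|\,e^{w(A)+G_{n+1}(A)}\,dA\le C L^d\sum_{k\ge1}\frac{k^{k-1}}{k!}(C_dz_0)^k\le CL^d,
\end{equation}
once $z_0$ is small.

Let $\mathcal N$ be the Markov kernel of step (c), and let $\psi=\psi_{n+1}$. The deleted clusters are disjoint. The probability that they are $A_1,\dots,A_m$, in this order, is at most $\frac1{m!}\prod_j\gamma e^{w(A_j)}$. Since $G_{n+1}$ is additive over particles, integrating out $A_1,\dots,A_m$ and summing over $m$ gives $\psi\mathcal N\le e^{\gamma\Gamma}\psi$. Relative entropy decreases under a Markov kernel, so
\[
H(f_n''\mathcal N|\psi)\le H(f_n''\mathcal N|\psi\mathcal N)+\gamma\Gamma\le H(f_n''|\psi)+C\gamma L^d .
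\]
Finally, $H(f|\psi_\lambda)=S(f)-\E G_\lambda+\log Z_\lambda$. Combining the three steps proves \eqref{one-step}.
\end{proof}

\begin{lemma}\label{apriori}
For large $L$,
\begin{align}
\E_{\nu_L}\sum_{x_i\in\Box}e^{W_i}&\le C/\alpha,\label{moment}\\
L^{-d-1}\sum_{n\le n(T)}I(f_n'')&\le C/\alpha .\label{Fisher}
\end{align}
Moreover, on each fixed ball the marginals of $\nu_L$ are uniformly absolutely continuous with respect to the Poisson process $\Pi$ of intensity $z_0M_{0,1}(v)\,dx\,dv$.
\end{lemma}

\begin{proof}
A cluster contained in $\omega_{n+1}$ was intact during the whole of step (c). So the expected number of particles deleted in that step is at least
\[
\gamma\,\E\sum_{\text{clusters }A\subset\omega_{n+1}}|A|e^{w(A)}\ge\gamma\,\E\sum_{i\in\omega_{n+1}}e^{W_i}.
\]
At most $CL^d$ particles are ever deleted. Also, $\E\sum_{i\in\omega_0}e^{W_i}\le CL^d$ by the bound \eqref{tree} with $G_0$. Averaging over $n$ gives \eqref{moment}.

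Next apply Lemma \ref{step} with the constant profile $(z,u,\theta)=(z_0,0,1)$, and call its Gibbs density $\psi_*$. The second and third terms on the right of \eqref{one-step} vanish, and $H(f_0|\psi_*)\le CL^d$. Summation yields \eqref{Fisher} and $H(f_n|\psi_*)\le CL^d$.

We have $\psi_*\,d\omega\le e^{z_0L^d}\Pi$. Let $g\ge0$ depend only on a cube of side $r$. Apply the entropy inequality to the sum of the translates of $g$ over $\lfloor L/r\rfloor^d$ disjoint cubes, and average over translations and time. This gives
\[
\E_{\nu_L}g\le Cr^d+\log\E_\Pi e^g .
\]
Taking for $g$ large multiples of indicator functions proves the last claim.
\end{proof}

\subsection{The limiting state}

By Lemma \ref{apriori}, along a subsequence $\Q_L$ converges to a measure $\Q$, carried by configurations in $\R^d$. The convergence holds against products of a continuous function of $(s,y)$ and a bounded \emph{measurable} local function of $\omega$. Indeed, uniform absolute continuity gives tightness on each ball, and it allows us to approximate measurable functions by continuous ones.

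A fixed translation of $\omega$ corresponds to a shift of $y$ of order $1/L$. Hence $\Q$ is invariant under translations of $\omega$. Its normalized last marginal $\nu$ is locally absolutely continuous, and satisfies \eqref{moment} by monotone approximation. By \eqref{bad}, $\nu$-almost every configuration is good.

\begin{lemma}\label{stationary}
The measure $\nu$ is invariant under $\Phi_t$ for $|t|\le1$.
\end{lemma}

\begin{proof}
Let $g=\exp(-\sum_ib(\zeta_i))$, where $b\ge0$ is Lipschitz with compact support. Step (b) changes the mean of $g$ by $O(\sqrt\gamma)$. After averaging over $(s,y)$, step (c) affects a given ball with probability $O(1/L)$. Shifting $n$ by one also costs $O(1/L)$. Hence
\[
\E_{\nu_L}g-\int_0^1\E_{\nu_L}g\circ\Phi_\tau\,d\tau\longrightarrow0 .
\]
By Lemma \ref{blocks}(ii), \eqref{bad} and \eqref{moment}, we may pass to the limit in both terms. Thus $\Phi_\tau\omega$ has law $\nu$ if $\omega$ has law $\nu$ and $\tau$ is independent and uniform on $[0,1]$.

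We remove the average over $\tau$ by the martingale proof of the Choquet--Deny theorem \cite{SZ}. For independent uniform $\tau_j$, the sequence
\[
m_k=\E_\nu\, g\circ\Phi_{\tau_1}\circ\dots\circ\Phi_{\tau_k}
\]
is a bounded martingale. All intermediate configurations are almost surely good, so \eqref{group} shows that $m_k$ is symmetric in $\tau_1,\dots,\tau_k$. By the Hewitt--Savage law its limit is constant, and therefore $m_1=m_0$ almost surely. Using countably many $g$, we find that $\nu$ is $\Phi_t$-invariant for almost every $t\in[0,1]$. Every $t\in(0,1]$ is the sum of two such times. Now \eqref{group} gives the claim, for negative times as well.
\end{proof}

A \emph{test field} is a bounded measurable function $\xi(\bz,\omega')\in\R^{dk}$ with two properties. It is Lipschitz and compactly supported in the $k$-tuple $\bz$, uniformly in $\omega'$. For each good $\omega'$, we have $\xi(\cdot,\omega')=\xi(\cdot,\omega'\cap B_r)$ for all large $r$. The field is \emph{local} if $r$ can be chosen independently of $\omega'$. By Rademacher's theorem and local absolute continuity, a test field is $\nu$-almost surely differentiable in $\bz$ at all points occurring in the sums $\Sigma$.

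\begin{lemma}\label{score}
There is a translation invariant function $J(\zeta,\omega')\in\R^d$ such that $J_i=J(\zeta_i,\omega\setminus\zeta_i)$ satisfies $\E_\nu\sum_{x_i\in\Box}|J_i|^2<\infty$ and
\begin{equation}\label{IBP}
-\E_\nu\Sigma\dv_v\xi=\E_\nu\Sigma\,(\mathbf J\cdot\xi)
\end{equation}
for every test field $\xi$. Here $\mathbf J\in\R^{dk}$ lists the $J_i$ of the particles in $\bz$.
\end{lemma}

\begin{proof}
First let $k=1$ and let $\xi$ be local. Put $\tilde\xi_i=\int\xi(\zeta_i-x,(\omega\setminus\zeta_i)-x)\,dx$. Integration by parts and the Cauchy--Schwarz inequality give
\[
\Big|\int\sum_i\dv_{v_i}\tilde\xi_i\,f_n''\,d\omega\Big|^2\le I(f_n'')\int\sum_i|\tilde\xi_i|^2f_n''\,d\omega .
\]
Average over $n$ and use \eqref{Fisher}. As in Lemma \ref{stationary}, the averages of $f_n''$ and of $f_n$ have the same local limit. Hence
\[
|\E_\nu\Sigma\dv_v\xi|^2\le\frac C\alpha\,\E_\nu\sum_{x_i\in\Box}|\tilde\xi_i|^2 .
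\]
The Riesz theorem provides a translation invariant $J$ with $-\E_\nu\Sigma\dv_v\xi=\E_\nu\sum_{x_i\in\Box}J_i\cdot\tilde\xi_i$. By translation invariance, this is \eqref{IBP}. For $k>1$, apply this to each particle of the tuple, after summing over the others. For a general test field, use $\xi(\cdot,\omega'\cap B_r)$ and let $r\to\infty$ by dominated convergence.
\end{proof}

\subsection{Convexity estimate for the limiting state}

Fix $0<h\le1$. Let $\mathcal O_k$ be the open set of $k$-particle data in $\R^d$ whose trajectory is regular on $[-h,h]$ and has no collision at the times $0,\pm h$. On $\mathcal O_k$ the maps $\Phi_{\pm h}$ are smooth, injective and volume preserving. The positions $x(t)\in\R^{dk}$ are locally Lipschitz in the data, uniformly for $|t|\le h$.

A \emph{Jacobi field} is a first variation $Y(t)=\delta x(t)$ of such a trajectory. Between collisions it is affine in $t$, with $\dot Y=\delta v$. At a collision \eqref{collision} occurring at time $t_*$, the contact vector varies by
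\begin{equation}\label{delta-e}
\delta_Ye=Y_i^--Y_j^-+(v_i^--v_j^-)\,\delta t_* .
\end{equation}
We recall the classical convexity property, with its proof.

\begin{lemma}\label{Jacobi}
For Jacobi fields $X$ and $Y$, the Wronskian $Y\cdot\dot X-\dot Y\cdot X$ is constant. In the sense of distributions,
\begin{equation}\label{convex}
\frac12\frac{d^2}{dt^2}|Y|^2=|\dot Y|^2+\sum_{\text{collisions}}\kappa\,|\delta_Ye|^2\,\delta_{t_*} .
\end{equation}
Arbitrary values at $0$ and $h$, or at $0$ and $-h$, determine a unique Jacobi field, and its initial derivative depends smoothly on the data.
\end{lemma}

\begin{proof}
At a collision we have $v^+-v^-=\kappa N$, where $N\in\R^{dk}$ has entries $e$ and $-e$ in the places $i$ and $j$. The collision point varies by $\eta=Y^\pm+v^\pm\delta t_*$, and $\eta\cdot N=e\cdot\delta_Ye=0$. Together with $|v^+|=|v^-|$, this gives $|Y^+|=|Y^-|$. Conservation of energy gives $v^+\cdot\dot X^+=v^-\cdot\dot X^-$, and hence
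\[
Y^+\cdot\dot X^+-Y^-\cdot\dot X^-=\eta\cdot\delta_X(\kappa N)=\kappa\,\delta_Ye\cdot\delta_Xe .
\]
This is symmetric in $X$ and $Y$, so the Wronskian does not jump. Taking $X=Y$ gives \eqref{convex}. By convexity, a field vanishing at two different times vanishes identically. The last claim follows by linear algebra.
\end{proof}

The next lemma is the point at which the collisions do the work usually done by the noise.

\begin{lemma}\label{rigid}
The state $\nu$ has the following properties.
\begin{itemize}
\item[(i)] For each $h$, almost surely, if two particles form a component on $[-h,h]$ and collide at a time in $(0,h)$, then $J_i-J_j$ is parallel to $v_i-v_j$.
\item[(ii)] Let $\epsilon>0$, and let $\xi$ be a local test field with $k=1$ which vanishes when $\operatorname{dist}(x,\omega')\le1+3\epsilon$. Then $\E_\nu\Sigma\dv_x\xi=0$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: transport of test fields.} We may assume $\epsilon\le1/3$. For $\bz\in\mathcal O_k$ and good $\omega'$, evolve $\bz$ and $\omega'$ separately, and put
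\[
D(\bz,\omega')=\inf_{|t|\le h}\operatorname{dist}(\Phi_t\bz,\Phi_t\omega'),
\]
where the distance refers to positions. Let $\chi_h$ be a smooth function of $D$ which equals $0$ for $D\le1+\epsilon$ and $1$ for $D\ge1+2\epsilon$. Let $\xi_0$ be a local test field supported in a compact subset of $\mathcal O_k$. By Lemma \ref{blocks}(ii), $\xi=\chi_h\xi_0$ is a test field.

Let $X_\pm$ be the Jacobi field along $\Phi_t\bz$ with $X_\pm(0)=\xi(\bz,\omega')$ and $X_\pm(\pm h)=0$. Consider the vector field $\Xi_\pm=(\xi,\dot X_\pm(0))$ in the variable $\bz$. Its push-forward by $\Phi_{\pm h}$ has no position component. We write it as $(0,\xi_\pm)$, so that
\[
\xi_\pm(\Phi_{\pm h}\bz,\Phi_{\pm h}\omega')=\dot X_\pm(\pm h).
\]
The field $\xi_\pm$ depends on its second argument only through the motion in a fixed ball during $[-2,2]$. It is therefore a test field.

If $D(\bz,\omega\setminus\bz)>1$, then by uniqueness the motion of $\omega$ on $[-h,h]$ is the union of the separate motions of $\bz$ and $\omega\setminus\bz$. The same statement holds when we start from time $\pm h$. So the flow gives a bijection between the tuples contributing to $\Sigma\dv_{x,v}\Xi_\pm(\omega)$ and those contributing to $\Sigma\dv_v\xi_\pm(\Phi_{\pm h}\omega)$. Since $\Phi_{\pm h}$ preserves volume, corresponding terms are equal. Lemma \ref{stationary} and \eqref{IBP} now give
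\begin{equation}\label{transport}
-\E_\nu\Sigma\dv_x\xi=\E_\nu\Sigma\big[\mathbf J(\pm h)\cdot\dot X_\pm(\pm h)-\mathbf J(0)\cdot\dot X_\pm(0)\big].
\end{equation}
Here $\mathbf J(t)$ is evaluated for the same particles in the configuration $\Phi_t\omega$.

\textbf{Step 2: $\mathbf J$ is a Jacobi field.} Let $Y_\pm$ be the Jacobi field with $Y_\pm(0)=\mathbf J(0)$ and $Y_\pm(\pm h)=\mathbf J(\pm h)$. The Wronskian of $X_\pm$ and $Y_\pm$ is constant, so \eqref{transport} becomes
\begin{equation}\label{two-sided}
\E_\nu\Sigma\dv_x\xi=\E_\nu\Sigma\big(\dot Y_+(0)\cdot\xi\big)=\E_\nu\Sigma\big(\dot Y_-(0)\cdot\xi\big).
\end{equation}
These expressions are integrable: on the support of $\xi$, the vector $\dot Y_\pm(0)$ is linear in $\mathbf J(0)$ and $\mathbf J(\pm h)$ with bounded coefficients.

Since $\xi_0$ and $\epsilon$ are arbitrary, almost surely $\dot Y_+(0)=\dot Y_-(0)$ for every tuple $\bz\in\mathcal O_k$ in $\omega$ with $D>1$. Almost surely, every component $A$ of the motion on $[-h,h]$ is such a tuple. Thus a single Jacobi field $Y_A$ takes the three values $\mathbf J(-h)$, $\mathbf J(0)$ and $\mathbf J(h)$.

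\textbf{Step 3: the case of equality.} By \eqref{convex},
\begin{multline}\label{second-difference}
\sum_{i\in A}\big(|J_i(h)|^2+|J_i(-h)|^2-2|J_i(0)|^2\big)\\
=2\int_{-h}^h(h-|t|)|\dot Y_A|^2dt+2\sum_{\text{collisions}}(h-|t_*|)\,\kappa\,|\delta_{Y_A}e|^2 .
\end{multline}
Sum over the components whose initial center of mass $x_A$ lies in $\Box$, and take expectations. Translation invariance, through the mass transport principle, and Lemma \ref{stationary} give
\[
\E_\nu\sum_{x_A\in\Box}\sum_{i\in A}|J_i(t)|^2=\E_\nu\sum_{x_i(t)\in\Box}|J_i(t)|^2=\E_\nu\sum_{x_i\in\Box}|J_i|^2<\infty,\qquad t=0,\pm h .
\]
So the left side of \eqref{second-difference} has mean zero. Therefore, almost surely, $\dot Y_A=0$ and $\delta_{Y_A}e=0$ for every component and every collision. In view of \eqref{delta-e}, this proves (i).

\textbf{Step 4: removal of the cutoff.} Let $\xi$ be as in (ii). For $k=1$, a particle with $D>1$ is a component by itself. Hence \eqref{two-sided} and Step 3 give $\E_\nu\Sigma\dv_x(\chi_h\xi)=0$ for every $h$. The Lipschitz constant of $\chi_h$ is at most $C/\epsilon$. For each good $\omega'$, we have $\chi_h=1$ near the support of $\xi(\cdot,\omega')$ once $h$ is small. Letting $h\to0$ proves (ii) by dominated convergence.
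\end{proof}

\subsection{Local equilibrium and the currents}

Let $\bU=(\bar\rho,\bar\rho\bar u,\bar E)$ and $\bF$ be the spatial averages of $\sU$ and $\sF$. They exist $\nu$-almost surely and in $L^1$ by the ergodic theorem.

\begin{lemma}\label{bounded}
Almost surely, $\bar\rho\le\rho_1$ and $|\bU|+|F(\bU)|\le C$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
The particles in a centered cube of large side $r$ have weight $r^d(a\bar\rho+\bar E/8+o(1))$. They have a spanning tree of length at most $r^d(C_*\bar\rho^{1-1/d}+o(1))$. If the first bracket had the larger limit, these sets would be clusters of unbounded weight, and some $W_i$ would be infinite. Hence
\[
a\bar\rho+\bar E/8\le C_*\bar\rho^{1-1/d}.
\]
This gives $\bar\rho\le\rho_1$, and $\bU=0$ if $\bar\rho=0$. If $\bar\rho>0$, it gives
\[
|\bU|+|F(\bU)|\le C\bar\rho\,(1+\bar E/\bar\rho)^{3/2}\le C\bar\rho^{\,1-3/(2d)},
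\]
which is bounded because $d\ge2$.
\end{proof}

\begin{lemma}\label{Gibbs}
The state $\nu$ is a mixture of the vacuum and of Gibbs states $\mu_\sigma$ with $\sigma=zM_{u,\theta}$ and $z<z_*$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a particle can be relocated.} Let $f$ be the density of $\nu$ on $B_{R+2}$. Fix the number of particles in $B_R$, their velocities, and the configuration in $B_{R+2}\setminus B_R$. The allowed positions of the inner particles form an open set. By Lemma \ref{rigid}(ii) and symmetry, the distributional gradient of $f$ vanishes on this set, for almost every choice of the fixed variables. So $f$ is almost everywhere constant on each of its connected components.

Let $x,y\in B_{r_0}$ be free for $\omega'$. Let $A$ be the set of particles of $\omega'$ that can be reached from $\omega'\cap B_{r_0+2}$ by steps of length at most $4$ between particles. A finite set connected by such steps is a cluster, so $A$ is finite when $\omega'$ is good. Suppose that $A\subset B_{R-4}$; this event depends only on $\omega'\cap B_R$.

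Choose a hyperplane containing $x$ and $y$. Move all particles of $A$ away from it, along its normal and at unit speed, for a time $2$. Particles on the hyperplane all go to the same side. Distances within $A$ do not decrease, nor do the distances to $x$ and $y$. Distances from $A$ to $\omega'\setminus A$ stay above $2$. At the end, every point of the segment $[x,y]$ is free. We can therefore carry an extra particle from $x$ to $y$, and then move $A$ back. It follows that, almost everywhere on $\{A\subset B_{R-4}\}$,
\[
f(\omega'\cup(x,v))=f(\omega'\cup(y,v)).
\]
Letting $R\to\infty$, we obtain
\begin{equation}\label{hop}
\E_\nu\Sigma\int b(x,y,v,\omega')\one_y(\omega')\,dy=\E_\nu\Sigma\int b(y,x,v,\omega')\one_y(\omega')\,dy
\end{equation}
for every local $b\ge0$ with bounded support in $(x,y)$. In the sums, $(x,v)\in\omega$ and $\omega'=\omega\setminus(x,v)$.

\textbf{Step 2: the Gibbs property.} Relation \eqref{hop} is a canonical Gibbs property. We pass to the grand canonical one in the manner of \cite{Ge}. Let $\beta(\omega)$ be the volume fraction of free points, and let $\pi(\omega;dv)$ be the spatial average of $\sum_{x_i\in\Box}\delta_{v_i}$. Neither changes when a particle is removed. By Lemma \ref{bounded} and \eqref{choice-a}, $\beta\ge1/2$.

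In \eqref{hop}, take $b=g(x,v,\omega')\one[y\in B_R]/|B_R|$. Here $g$ is the product of a bounded function of $v$ and a bounded local function of $(x,\omega')$ with bounded support in $x$. As $R\to\infty$, the ergodic theorem gives
\[
\E_\nu[\beta\,\Sigma g]=\E_\nu\iint g(x,v,\omega)\one_x(\omega)\,dx\,\pi(dv).
\]
Both sides are measures in $g$, so the identity holds for all $g\ge0$. Replacing $g$ by $g/\beta$ gives \eqref{GNZ} with the random activity measure $\sigma=\pi/\beta$. Its mass is at most $2\rho_1<z_*$. We may multiply $g$ by any nonnegative function of $\sigma$. Hence, by Proposition \ref{equilibrium}(i), the conditional law given $\sigma$ is $\mu_\sigma$, or the vacuum if $\sigma=0$.

\textbf{Step 3: the velocities are Maxwellian.} Use \eqref{IBP} with $\xi=b(v)g(x,\omega')$ and $b\in C_c^\infty$, and rewrite both sides by \eqref{GNZ}. Since $g$ is arbitrary,
\[
-\int\dv b\,d\sigma=\int J(x,v,\omega)\cdot b(v)\,\sigma(dv)
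\]
for almost every $\omega$ and almost every free $x$. So $\sigma$ has a density in $W^{1,1}$, and $J=\nabla\sigma/\sigma=:J_\sigma(v)$ holds $\sigma$-almost everywhere.

By \eqref{choice-a}, almost every $\omega$ has an empty ball of radius $6$. Given $v\ne v_*$, let $h=1/m$ be small. Then there is a set of positive measure of positions near the center of this ball such that two added particles with velocities $v,v_*$ collide in $(0,h)$ and stay away from $\Phi_t\omega$ for $|t|\le h$. By Lemma \ref{rigid}(i) and two applications of \eqref{GNZ}, there is a scalar function $\varrho$ with
\[
J_\sigma(v)-J_\sigma(v_*)=\varrho(v,v_*)(v-v_*)\qquad\text{for $\sigma\otimes\sigma$-almost every }(v,v_*).
\]
Almost every triple of velocities is non-collinear, because $d\ge2$. Summing the identity around such a triangle shows that its three values of $\varrho$ agree. So $\varrho$ is constant, and $\nabla\sigma=(b_0+\varrho v)\sigma$ in distributions for some $b_0\in\R^d$. The nonzero finite solutions of this equation are the measures $zM_{u,\theta}$.
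\end{proof}

\begin{lemma}\label{closure}
We have $\bF=F(\bU)$, $\nu$-almost surely.
\end{lemma}

\begin{proof}
Each component conserves $\sum\phi(v_i)$, so $\bU$ is preserved by the flow, again by mass transport. By Lemma \ref{Gibbs}, $\bU$ determines $\sigma$. We may therefore condition on $\sigma=zM_{u,\theta}$ and keep stationarity. The vacuum case is trivial. By ergodicity, it suffices to show that $\E\sum_{x_i\in\Box}j_i^\tau=\tau F(\bU)$.

For a component $A$, definition \eqref{currents} and the rule \eqref{collision} give
\begin{equation}\label{split}
\sum_{i\in A}j_i^\tau=\int_0^\tau\sum_{l\in A}\phi(v_l)\otimes v_l\,dt+\sum_{\text{collisions in }[0,\tau]}\kappa\Big(0,e,e\cdot\frac{v+v_*}2\Big)\otimes e,
\end{equation}
where $v,v_*$ are the incoming velocities. By stationarity, the first term has mean $\tau\big[\bU\otimes u+\bar\rho\theta\,(0,I,u)\big]$ per unit volume.

We claim that the mean number of collisions per unit volume and unit time is given by the usual flux measure
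\begin{equation}\label{flux}
\tfrac12\,q(z)\,\kappa_+\,de\,\sigma(dv)\,\sigma(dv_*),\qquad\kappa=-(v-v_*)\cdot e .
\end{equation}
Test against a nonnegative, symmetric, continuous function of $(e,v,v_*)$ with compact support. By \eqref{GNZ} applied twice, the pairs whose free flights lead to contact within a time $\delta$ have intensity $\delta+o(\delta)$ times \eqref{flux}. Count such pairs at all multiples of $\delta$. Every actual collision is counted once $\delta$ is small, so Fatou's lemma gives the upper bound. Conversely, such a pair does collide unless it meets the separate motion of the remaining configuration within the time $\delta$. By \eqref{GNZ} and dominated convergence, this exception has intensity $o(\delta)$. This gives the lower bound and proves the claim.

Under $M_{u,\theta}\otimes M_{u,\theta}$, the mean of $\kappa_+^2$ is $\theta$, and $(v+v_*)/2$ is independent of $\kappa$ with mean $u$. So the second term of \eqref{split} has mean
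\[
\tau\theta\,\frac{|\mathbb S^{d-1}|}{2d}z^2q(z)\,(0,I,u)
\]
per unit volume. By \eqref{virial} and \eqref{pressure}, the two means add up to $\tau F(\bU)$.
\end{proof}

\subsection{Proof of Proposition \ref{total}}

We work along the subsequence defining $\Q$, and put
\[
\mathcal Y(t)=\int_{\{s\le t\}}|\bU(\omega)-U(s,y)|^2\,d\Q .
\]
This function is bounded by Lemma \ref{bounded}.

\textbf{Step 1: the upper bound.} Each component conserves $\sum\phi(v_l)$. In its contribution to $G_\lambda(\Phi_\tau\omega)-G_\lambda(\omega)$, we may therefore subtract from $\lambda$ its value at $x_i/L$, for any particle $i$ of the component. Expand $\lambda$ at this point and average over $i$. With Lemma \ref{blocks}(i), this gives
\[
G_{n+1}(\Phi_\tau\omega)-G_n(\omega)=\frac1{2L}\sum_i\big[\partial_t\lambda\cdot\phi(v_i)+2\nabla\lambda:j_i^\tau\big]+O\Big(L^{-2}\sum_iW_i^3\Big),
\]
where the derivatives are taken at $(n/(2L),x_i/L)$.

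Now sum \eqref{one-step} over $n<n(t)$, starting from $H_0=0$. The error terms are controlled by \eqref{moment}. By Proposition \ref{equilibrium}(iv) and \eqref{potentials},
\[
L^{-d}\log\frac{Z_{n(t)}}{Z_0}=\int_0^t\!\!\int_{\T^d}\partial_t\lambda\cdot U\,dy\,ds+o(1).
\]
Using also the second identity in \eqref{symmetric}, we obtain, uniformly in $t$,
\begin{equation}\label{H-R}
L^{-d}H_{n(t)}\le\int_{\{s\le t\}}\mathcal R(s,y;\sU,\sF)\,d\Q_L+C\alpha+o(1).
\end{equation}

By \eqref{current-bound} and \eqref{moment}, $\sU$ and $\sF$ are bounded in $L^2(\Q_L)$, uniformly in $L$. By Lemma \ref{blocks}(ii) and \eqref{bad}, they can be approximated in $L^1(\Q_L)$ by bounded local functions, uniformly for large $L$. So we may replace $\Q_L$ by $\Q$ in \eqref{H-R}. The convergence is uniform in $t$, because the $L^2$ bound gives equicontinuity.

The function $\mathcal R$ in \eqref{remainder} is affine in its last two arguments, and $\Q$ is invariant under translations of $\omega$. We may thus replace $(\sU,\sF)$ by $(\bU,\bF)$. Lemmas \ref{bounded} and \ref{closure}, together with \eqref{quadratic}, bound the resulting integral by $C\mathcal Y(t)$. This proves \eqref{upper}. Negative powers of $\alpha$ have entered only in the term $o(1)$.

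\textbf{Step 2: the lower bound.} Let $\lambda^1,\lambda^2,\dots$ be dense among the constant parameters with $z<z_*$. Put
\[
\Psi^*_m(V)=\max_{j\le m}\big(\lambda^j\cdot V-\Psi(\lambda^j)\big),\qquad\Psi^*=\sup_m\Psi^*_m .
\]
For a cube $\Lambda$ of side $r$, let $V_\Lambda=r^{-d}\sum_{x_i\in\Lambda}\phi(v_i)$. By Proposition \ref{equilibrium}(ii), the integral of $\exp(r^d\Psi^*_m(V_\Lambda))$ over the configurations in $\Lambda$ is at most $e^{o(r^d)}$.

Cover the torus by disjoint cubes of side $r$, up to a fraction $O(r/L)$ of its volume. Apply the entropy inequality $S(f)\ge\E g-\log\int e^g\,d\omega$ with
\[
g=\sum_{\Lambda}r^d\Psi^*_m(V_\Lambda)+\sum_{\text{uncovered }i}\lambda^1\cdot\phi(v_i).
\]
Dropping the hard-core constraint between different pieces only increases $\int e^g\,d\omega$. Average over translations of the covering and over time. Then let $L\to\infty$, $r\to\infty$ and $m\to\infty$, in this order. The $L^1$ ergodic theorem and monotone convergence give
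\[
\liminf_{L\to\infty}\int_0^tL^{-d}S(f_{n(s)})\,ds\ge\int_{\{s\le t\}}\Psi^*(\bU)\,d\Q .
\]
Since $H_n=S(f_n)-\E G_n+\log Z_n$, it follows that
\[
\liminf_{L\to\infty}\int_0^tL^{-d}H_{n(s)}\,ds\ge\int_{\{s\le t\}}\big[\Psi^*(\bU)-\lambda\cdot\bU+\Psi(\lambda)\big]\,d\Q .
\]

Finally, test the supremum defining $\Psi^*(\bU)$ with $\lambda+\delta(\bU-U)$. By Lemma \ref{bounded}, this parameter has $z<z_*$ and positive temperature for a fixed small $\delta>0$. Since $U=\nabla\Psi(\lambda)$, the last integrand is at least $(\delta-C\delta^2)|\bU-U|^2$. This proves \eqref{lower}.\qed

\section{Proof of main result}\label{sec:proof}

\subsection{Proof of Theorem \ref{main}}

Let $\gamma L\to\alpha\in(0,1]$. Choose a sequence realizing the upper limit in \eqref{main-alpha}, and pass to the subsequence given by Proposition \ref{total}. Inserting \eqref{upper} into \eqref{lower}, we find
\[
\mathcal Y(t)\le C\int_0^t\big(\alpha+\mathcal Y(s)\big)\,ds .
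\]
Gronwall's lemma gives $\mathcal Y\le C\alpha$, and \eqref{upper} then gives \eqref{main-alpha}.

The sequence $\gamma$ was arbitrary. So, by compactness of $[1/m,1]$, for each integer $m\ge1$ there is $L_m$ such that
\[
\max_{n\le2LT}L^{-d}H_n\le C\gamma L+\frac1m\qquad\text{whenever }L\ge L_m\text{ and }\frac1m\le\gamma L\le1 .
\]
We may assume that $L_m$ increases to infinity. Setting $\alpha_L=1/m$ for $L_m\le L<L_{m+1}$ proves \eqref{main-zero}.\qed

\subsection{Proof of Corollary \ref{cor}}

Let $\lambda$ and $U$ be taken at time $n/(2L)$, and put
\[
\Delta=L^{-d}\sum_{i\in\omega_n}\varphi(x_i/L)\cdot\phi(v_i)-\int_{\T^d}\varphi\cdot U\,dy .
\]
For small $\delta>0$, Proposition \ref{equilibrium}(iv) and \eqref{potentials} give
\[
L^{-d}\log\E_{\psi_n}e^{\pm\delta L^d\Delta}=\int_{\T^d}\big[\Psi(\lambda\pm\delta\varphi)-\Psi(\lambda)\mp\delta\varphi\cdot U\big]dy+o(1)\le C\delta^2+o(1),
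\]
uniformly in $n\le2LT$. By the entropy inequality and $e^{|x|}\le e^x+e^{-x}$,
\[
\E|\Delta|\le\delta^{-1}\big(L^{-d}H_n+C\delta^2+o(1)\big).
\]
Use \eqref{main-zero} and then let $\delta\to0$. Since $U$ is continuous in time, this proves the first claim.

Take $\varphi=(1,0,0)$ and recall that \eqref{Euler} conserves mass. The expected numbers of particles in $\omega_0$ and in $\omega_{n(T)}$ then differ by $o(L^d)$, which is the second claim.\qed

\end{document}
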